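\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\numberwithin{equation}{section}

\begin{document}
\title[A non-archimedean Bishop theorem]{Bishop's extension theorem for analytic subvarieties over non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G22; Secondary 32P05, 32D15}
\keywords{Berkovich spaces, extension of analytic sets, pluripolar sets}

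\begin{abstract}
We consider analytic subvarieties of the complement of a closed complete pluripolar subset of a Berkovich space.
We prove that such a subvariety has analytic closure if and only if its volume is locally finite.
The ground field is algebraically closed, of any characteristic.
Earlier extension theorems, due to L\"utkebohmert, require the removed set to be analytic and of dimension at most that of the subvariety.
The corresponding results for complex spaces are due to Bishop and El Mir.
\end{abstract}
\maketitle

\section{Introduction}
Suppose that an analytic subvariety of a Berkovich space is given only outside a small closed set.
Our aim is to decide, in terms of its volume, whether it extends across that set.

We begin with the definitions.
Let $K$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value.
Affinoid spaces are strictly $K$-affinoid unless we say otherwise.
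A \textit{subvariety} of a $K$-analytic space is a reduced Zariski closed analytic subspace.

\begin{dfn}\label{polar}
A closed subset $E$ of an affinoid space $U$ is {\em complete pluripolar} if there is a decreasing sequence of functions
$$u_j=\frac{1}{m_j}\log\max_{1\le i\le n_j}|f_{ji}|\qquad (m_j\in\mathbb{Z}_{>0},\ f_{ji}\in\OO(U))$$
whose limit $u$ satisfies $E=\{u=-\infty\}$.
A closed subset $E$ of an analytic space is {\em locally complete pluripolar} if every point has an affinoid neighborhood $U$ in which $E\cap U$ is complete pluripolar.
\end{dfn}

Zariski closed sets have this property: take a constant sequence.

Let $X$ be a $K$-analytic space without boundary, $E\subset X$ a closed subset, and $Y$ a subvariety of $X\setminus E$ of pure dimension $d$.
For $r\in\R^d$, let $\eta_r$ be the monomial point of the affine $d$-space with radii $e^{r_1},\dots,e^{r_d}$.
For an open set $V\subset X$, a compact set $C\subset V$, and $g\in\OO(V)^d$, we put
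$$\deg_{g,C}(r):=\sum_{y\in Y\cap C,\ g(y)=\eta_r}[\HH(y):\HH(\eta_r)]\ \in\ \mathbb{Z}_{\geq0}\cup\{\infty\}.$$
Note that $C$ is allowed to meet $E$.

\begin{dfn}\label{volume}
We say that $Y$ has {\em locally finite volume in $X$} if, for all such $V$, $C$, and $g$, the upper Lebesgue integral of $\deg_{g,C}$ over every bounded box of $\R^d$ is finite.
\end{dfn}

Up to normalization, these integrals are the masses on $Y$ of the forms
$$d'\log|g_1|\wedge d''\log|g_1|\wedge\dots\wedge d'\log|g_d|\wedge d''\log|g_d|$$
of Chambert-Loir and Ducros \cite{CLD12}.
Only Definition \ref{volume} is used below.

When $E$ is Zariski closed of dimension less than $d$, L\"utkebohmert proved that $Y$ always extends \cite{Lut74}.
This is the rigid analytic form of the theorem of Remmert and Stein \cite{RS53}.
He also treated the case $\dim E=d$, where extension across one point of a component of $E$ implies extension across that component; see the survey \cite{Lut22}.
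We know of no earlier volume criterion for extension when $E$ has larger dimension or is not analytic.
We prove the following.

\begin{thm}\label{main}
Let $X$ be a $K$-analytic space without boundary, $E\subset X$ a closed locally complete pluripolar subset, and $Y$ a subvariety of $X\setminus E$ of pure dimension $d$.
Then the closure of $Y$ is Zariski closed in $X$ if and only if $Y$ has locally finite volume in $X$.
\end{thm}

Together with GAGA, this gives a criterion for algebraicity.

\begin{cor}\label{alg}
In Theorem \ref{main}, let $X=Z^{\an}$ for a proper algebraic variety $Z$ over $K$.
Then $Y$ has locally finite volume in $X$ if and only if $Y=W^{\an}\setminus E$ for a closed algebraic subvariety $W\subset Z$ of pure dimension $d$.
\end{cor}

The proof also gives two statements in which no volume appears.
Let $k$ be the residue field of $K$. For a point $x$, we put
$$\delta(x):=\trdeg_k\wt{\HH(x)}+\dim_{\mathbb{Q}}\bigl(|\HH(x)^\times|/|K^\times|\bigr)\otimes\mathbb{Q}.$$

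\begin{cor}\label{small}
Let $X$, $E$, and $Y$ be as in Theorem \ref{main}.
If $\delta(x)<d$ for every point $x\in E$ in the closure of $Y$, then this closure is Zariski closed.
\end{cor}

The Remmert--Stein theorem on $X$ is the case of Corollary \ref{small} in which $E$ is Zariski closed of dimension less than $d$.
The second part of the next statement is the analogue of Rad\'o's theorem.

\begin{cor}\label{rado}
Let $X$ be a normal $K$-analytic space without boundary.
\begin{enumerate}
\item Let $E\subset X$ be closed, nowhere dense, and locally complete pluripolar. An analytic function on $X\setminus E$ which is locally bounded on $X$ extends analytically to $X$.
\item Let $h$ be an analytic function on an open set $\Omega\subset X$. If the extension of $|h|$ by zero is continuous on $X$, then the extension of $h$ by zero is analytic on $X$.
\end{enumerate}
\end{cor}

All of these results rest on the following theorem, in which the open set is arbitrary.

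\begin{thm}\label{finite}
Let $U$ be an affinoid space, and $Y$ a nonempty subvariety of pure dimension $d$ of an open subset of $U$.
Assume that there is a finite set $S\subset Y$ such that
$$\sup_Y|h|=\max_S|h|\qquad\text{for every }h\in\OO(U).$$
Then the Zariski closure of $Y$ in $U$ has pure dimension $d$, and its Shilov boundary is contained in $S$.
\end{thm}

For complex spaces, the analogues of Theorem \ref{main} and Corollary \ref{small} with $E$ analytic are due to Bishop \cite{Bis64}, and the volume criterion for algebraicity is due to Stoll \cite{Sto64}.
Skoda \cite{Sko82} and El Mir \cite{ElM84} extended Bishop's theorem to closed positive currents and to complete pluripolar sets.
The idea of obtaining analytic structure from a maximum principle and finite fibers also goes back to Bishop \cite{Bis63}.
Our way of carrying it out uses lifts of bases from the residue field, a technique of Bosch \cite{Bos69}.

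Section 2 collects facts on reductions of affinoid spaces.
In Section 3, we show that a complete pluripolar set can be ignored in the maximum principle on $Y$.
Theorem \ref{finite} is proved in Section 4.
In Section 5, we first prove an affinoid form of Theorem \ref{main}, and then deduce the theorem and its corollaries.
Section 6 contains three examples.

\section{Preliminaries on reductions of affinoid spaces}
Our references are \cite{Ber90} and \cite{BGR84}.
For dimension, irreducible components, and ground field extension, we use \cite{Duc09} and \cite[Chapters 1 and 2]{Duc18}.
In particular, the dimension of an analytic space is the supremum of $\delta$ on it.
Reducedness and pure dimensionality pass to analytic domains.
Since $K$ is algebraically closed, they also survive every ground field extension.

If $Y$ has dimension $d$ and $g\in\OO(Y)^d$, then the fiber of $g$ over $\eta_r$ has dimension zero, because $\delta(\eta_r)=d$.
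Hence $[\HH(y):\HH(\eta_r)]$ is finite at each point $y$ of this fiber.

We denote by $\D^d$ the closed unit polydisc, by $T_d$ its ring of functions, and by $\eta$ its Gauss point.
For an affinoid space $U=\MM(A)$, we write $\wt A$ for the reduction of $A$ and $\Gamma(U)$ for the Shilov boundary.
For $y\in U$, the image of $\wt A$ in $\wt{\HH(y)}$ is denoted by $\wt A(y)$.
It is a finitely generated domain over $k$.

\begin{lem}\label{facts}
Let $U=\MM(A)$ be an affinoid space.
\begin{enumerate}
\item The set $\Gamma(U)$ is finite, and consists of the points which reduce to generic points of $\operatorname{Spec}\wt A$.
If $U$ has pure dimension $d$, then so does $\wt A$. In this case, every $y\in\Gamma(U)$ satisfies $\trdeg_k\wt{\HH(y)}=d$ and $|\HH(y)^\times|=|K^\times|$.
\item A homomorphism of affinoid algebras is finite if and only if its reduction is finite.
\item Let $V$ be an affinoid neighborhood of $y$ in $U$, and $W\subset V$ a subvariety containing $y$.
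If $h\in\OO(W)$ satisfies $|h|\le1$ on $W$, then the residue class of $h(y)$ is integral over $\wt A(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion of (1) is \cite[Proposition 2.4.4]{Ber90}, and the rest follows by Noether normalization.
Assertion (2) is \cite[Theorem 6.3.5/1]{BGR84}.
In (3), the point $y$ lies in the relative interior of $W\to U$ by \cite[Proposition 2.5.8 and Corollary 2.5.13]{Ber90}.
The integrality is then the criterion of \cite[Proposition 2.5.2]{Ber90}.
\end{proof}

\begin{dfn}
For a subvariety $Y$ of pure dimension $d$ of an open subset of $U=\MM(A)$, we put
$$\Sigma(Y):=\{\,y\in Y\mid \dim\wt A(y)=d\,\}.$$
\end{dfn}

\begin{lem}\label{sigma}
For every affinoid domain $W$ of $Y$, we have $\Sigma(Y)\cap W\subset\Gamma(W)$.
In particular, $\Sigma(Y)$ is locally finite in $Y$.
If $Y$ is a subvariety of $U$ itself, then $\Sigma(Y)=\Gamma(Y)$.
\end{lem}
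\begin{proof}
For $y\in\Sigma(Y)\cap W$, the ring $\wt{\OO(W)}(y)$ contains $\wt A(y)$, and so has dimension $d$.
Thus $y$ reduces to a generic point.
If $Y$ is a subvariety of $U$, then $\wt{\OO(Y)}$ is finite over $\wt A$, which gives the opposite inclusion.
\end{proof}

\section{Pluripolar sets and the maximum principle}
Throughout this section, $U=\MM(A)$ is an affinoid space, $E\subset U$ is closed, and $Y$ is a subvariety of $U\setminus E$ of pure dimension $d$.
A \textit{chart} at $y\in Y$ is a space $W=V\cap Y$, where $V\subset U\setminus E$ is an affinoid neighborhood of $y$ in $U$.

We first give a way to recognize points of $\Sigma(Y)$.

\begin{lem}\label{peak}
Let $W$ be a chart at $y$, and let $p\in A$ satisfy $|p(y)|=1$.
Assume that, for every $a\in A$ with $a(y)\ne0$, we have
\begin{equation}\label{eqpeak}
\max_W|ap^N|\le|a(y)|\qquad\text{for all sufficiently large }N.
\end{equation}
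Then $y\in\Sigma(Y)$.
\end{lem}
\begin{proof}
We start by showing that $y\in\Gamma(W)$.
Taking $a=1$, we see that $|p|\le1$ on $W$.
Let $\Gamma'$ be the set of points of $\Gamma(W)$ at which $|p|=1$.
By \eqref{eqpeak}, we have $|a(y')|\le|a(y)|$ for $y'\in\Gamma'$ whenever $a(y)\neq0$.
Adding small constants to $a$, we get the same inequality when $a(y)=0$.
On the other hand, $|a(y)|\le\max_{\Gamma(W)}|ap^N|$ for every $N$.
Letting $N\to\infty$, we obtain
$$|a(y)|=\max_{y'\in\Gamma'}|a(y')|\qquad(a\in A).$$
If $y\notin\Gamma'$, then for each $y'\in\Gamma'$ there is $a_{y'}\in A$ with $|a_{y'}(y')|<|a_{y'}(y)|$.
The product of the $a_{y'}$ violates the last equality.
Hence $y\in\Gamma(W)$.

By Lemma \ref{facts} (1), the field $\wt{\HH(y)}$ has transcendence degree $d$, and $|\HH(y)^\times|=|K^\times|$.
Let $a\in A$ satisfy $|a(y)|=1$.
For large $N$, both $ap^N$ and $p^N$ are bounded by $1$ on $W$.
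Their residue classes at $y$ are non-zero, and are integral over $\wt A(y)$ by Lemma \ref{facts} (3).
So the residue class of $a(y)$ is algebraic over $\Frac\wt A(y)$.
Every non-zero element of $\wt{\HH(y)}$ is a quotient of two such classes.
Therefore $\dim\wt A(y)=d$.
\end{proof}

\begin{lem}\label{attain}
Let $h\in A$, and assume that $\{y\in Y\mid|h(y)|\ge c\}$ is compact and nonempty for some $c>0$.
Then $|h|$ attains its maximum over $Y$ at a point of $\Sigma(Y)$.
\end{lem}
\begin{proof}
The maximum is attained on a nonempty compact set $M\subset Y$.
It is also the maximum over some chart, so it lies in $|K^\times|$, and we may assume that it is $1$.
Cover $M$ by finitely many charts $W_j$.
Each $W_j\cap M=W_j\cap\{|h|\ge1\}$ is affinoid.
Hence there is a finite set $S\subset M$ such that $\max_M|a|=\max_S|a|$ for all $a\in A$.
We take $S$ minimal, and fix $y\in S$.

By minimality, there is $g\in A$ such that $g(y)\ne0$ and $|g(y)|>|g(y')|$ for all $y'\in S\setminus\{y\}$.
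Since $|g(y)|=\max_M|g|\in|K^\times|$, we may assume that $|g(y)|=1$.
Let $W$ be a chart at $y$.
Choose $n$ so that $p:=gh^n$ has absolute value less than $1$ on the finite set $\Gamma(W)\setminus M$.

Let $a(y)\ne0$, and let $N$ be large.
The inequality $|ap^N|\le|a(y)|$ holds on $S$, and hence on $M$.
It also holds on $\Gamma(W)\setminus M$.
So it holds on $W$, and Lemma \ref{peak} shows that $y\in\Sigma(Y)$.
\end{proof}

In Definition \ref{polar}, we may multiply $f_{ji}$ by $\lambda^{m_j}$ for a small $\lambda\in K^\times$.
From now on, we therefore assume that $u_j\le0$.

\begin{prp}\label{max}
Assume that $E$ is complete pluripolar and $Y$ is nonempty.
Then $\Sigma(Y)$ is nonempty, and
$$\sup_Y|h|=\sup_{\Sigma(Y)}|h|\qquad\text{for every }h\in A.$$
\end{prp}
\begin{proof}
We may assume that $|h|\le1$ on $U$.
Fix $y_0\in Y$ with $h(y_0)\ne0$, and an integer $N\ge1$.
Note that $u(y_0)$ is finite.
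The functions $u_j$ are continuous and decrease to $-\infty$ on the compact set $E$.
Hence, for some $j$, we have
$$u_j<u(y_0)+N\log|h(y_0)|\qquad\text{on }E.$$
Put $m:=m_j$. Choose $f$ among the $f_{ji}$ with $|f(y_0)|=e^{mu_j(y_0)}$, and put $g:=fh^{Nm}$.
On $E$, we have
$$|g|<e^{mu(y_0)}|h(y_0)|^{Nm}\le|g(y_0)|.$$
Since $Y\cup E$ is compact, the set $\{y\in Y\mid|g(y)|\ge|g(y_0)|\}$ is compact.
By Lemma \ref{attain}, there is $y\in\Sigma(Y)$ with $|g(y)|\ge|g(y_0)|$.
As $|f|\le1$, it follows that
$$|h(y)|\ge e^{u(y_0)/N}|h(y_0)|.$$
Letting $N\to\infty$ proves the equality.
The case $h=1$ shows that $\Sigma(Y)$ is nonempty.
\end{proof}

\section{Analytic subvarieties with a finite boundary}
The purpose of this section is to prove Theorem \ref{finite}.
We shall embed the ring of the Zariski closure of $Y$ into a finite-dimensional space over
$$F:=\HH(\eta),$$
and show that it is finite over $T_d$ by looking at its reduction.

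Let $x=(x_1,\dots,x_d)$ be the coordinates of $\D^d$.
We have $|F^\times|=|K^\times|$ and $\wt F=k(x)$.
We give $F^N$ the maximum norm.
For a $T_d$-submodule $M\subset F^N$, we denote by $\wt M\subset k(x)^N$ the image of the unit ball of $M$.
An \textit{orthonormal basis} of a Banach space is a family $(v_i)$ such that every element is uniquely a sum $\sum c_iv_i$ with $c_i\to0$, and has norm $\max|c_i|$.

\begin{lem}\label{module}
If $\wt M$ is finitely generated over $k[x]$, then $M$ is finitely generated over $T_d$ and closed in $F^N$.
\end{lem}
\begin{proof}
Successive approximation need not converge here, since the valuation of $K$ is not discrete.
We therefore pass to a subfield.

Let $K_0\subset K$ be maximal among the subfields having the same value group as the prime field.
It is complete, and its valuation is discrete or trivial.
Its residue field $k_0$ is $k$.
Indeed, suppose that $\alpha\in k\setminus k_0$.
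If $\alpha$ is transcendental over $k_0$, adjoin any lift of it.
Otherwise, lift its minimal polynomial to a monic polynomial over $K_0$, and adjoin a root which reduces to $\alpha$.
In both cases the value group is unchanged, contrary to maximality.

Let $F_0$ be the closure of $K_0(x)$ in $F$.
The closed $K$-linear span of $F_0$ is a subring of $F$ containing $K[x]$.
A polynomial of norm $1$ can be written as $q_0+q_1$, with $q_0\in K_0[x]$ and $|q_1|<1=|q_0|$.
By the geometric series, its inverse lies in this subring.
Hence the closed $K$-linear span of $F_0$ is $F$.

Consider a family in the unit ball of $F_0^N$ which lifts a $k$-basis of $k(x)^N$.
Since $|F_0^\times|=|K_0^\times|$ is discrete or trivial, it is an orthonormal basis of $F_0^N$ over $K_0$.
It is orthonormal over $K$, because its reduction is linearly independent over $k$.
By the previous paragraph, it is an orthonormal basis of $F^N$ over $K$.

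Take $b_1,\dots,b_s$ in the unit ball of $M$ whose reductions generate $\wt M$.
Choose a set $\Lambda$ of pairs $(\alpha,j)$ such that the elements $x^\alpha\wt b_j$, for $(\alpha,j)\in\Lambda$, form a $k$-basis of $\wt M$.
Complete them to a $k$-basis of $k(x)^N$ by elements $\wt v_i$.
Lift $\wt b_j$ and $\wt v_i$ to elements $b_j^0$ and $v_i$ of $F_0^N$.
Then the $x^\alpha b_j^0$ and the $v_i$ form an orthonormal basis of $F^N$ over $K$.
We have the uniform bound
$$\|x^\alpha b_j-x^\alpha b_j^0\|\le\max_{1\le l\le s}\|b_l-b_l^0\|<1.$$
So the operator which sends $x^\alpha b_j^0$ to $x^\alpha b_j$ and fixes the $v_i$ is an isometric automorphism.
Thus the $x^\alpha b_j$, for $(\alpha,j)\in\Lambda$, and the $v_i$ also form an orthonormal basis.

Let $M'$ be the closed span of these $x^\alpha b_j$, and $M''$ that of the $v_i$.
Then
$$F^N=M'\oplus M'',\qquad M'\subset\sum_jT_db_j\subset M.$$
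If $M\ne M'$, then $M\cap M''$ contains an element of norm $1$.
Its reduction is a non-zero element of $\wt M$ in the span of the $\wt v_i$, which is impossible.
Hence $M=M'=\sum_jT_db_j$.
\end{proof}

The following statement is a more precise form of Theorem \ref{finite}.

\begin{prp}\label{structure}
Let $U=\MM(A)$, $Y$, and $S$ be as in Theorem \ref{finite}, and let $Z$ be the Zariski closure of $Y$ in $U$.
Then $Z$ has pure dimension $d$, and
$$\Gamma(Z)=\Sigma(Y)\subset S.$$
Moreover, there is a finite morphism $\pi\colon Z\to\D^d$ such that $\OO(Z)$ is torsion-free over $T_d$ and $\pi^{-1}(\eta)=\Sigma(Y)$.
\end{prp}
\begin{proof}
We may assume that $S$ is minimal.
For $y\in S$, there is then $p\in A$ such that $p(y)\neq0$ and $|p(y)|>|p(y')|$ for all $y'\in S\setminus\{y\}$.
The number $|p(y)|$ is the maximum of $|p|$ on a chart at $y$, so we may assume that it is $1$.
The hypothesis on $S$ gives \eqref{eqpeak}.
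By Lemma \ref{peak}, we have $S\subset\Sigma(Y)$.

Apply Noether normalization to the image of $\wt A$ in $\prod_{y\in S}\wt A(y)$, and lift the resulting elements to $A$.
We obtain a morphism $\pi\colon U\to\D^d$ such that $k[x]\to\wt A(y)$ is finite for every $y\in S$.
It is injective because $\dim\wt A(y)=d$.
So $\pi(y)=\eta$, and $\HH(y)$ is a finite extension of $F$.

By the stability theorem \cite[Theorem 5.3.2/1 and Section 3.6]{BGR84}, every finite extension of $F$ has an orthogonal basis over $F$.
This basis can be scaled to be orthonormal, since $|F^\times|$ is divisible.
Hence there is an $F$-linear isometry
$$\prod_{y\in S}\HH(y)\cong F^N,$$
where the left side has the maximum norm.

Put $B:=\OO(Z)$.
An element of $A$ vanishes on $Y$ if and only if it vanishes on $S$.
So $B$ is a $T_d$-submodule of $F^N$, with the induced norm $\|h\|=\max_S|h|$.
If $\|h\|\le1$, then $|h|\le1$ on $Y$.
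By Lemma \ref{facts} (3), the residue class of $h(y)$ is then integral over $\wt A(y)$, and hence over $k[x]$, for each $y\in S$.
The integral closure of $k[x]$ in the finite extension $\wt{\HH(y)}$ of $k(x)$ is a finite $k[x]$-module.
Therefore Lemma \ref{module} applies to $M=B$.

It follows that $B$ is finite and torsion-free over $T_d$, so $Z$ has pure dimension $d$.
It also follows that $B$ is complete for $\|\cdot\|$.
By the open mapping theorem, this norm is equivalent to the quotient norm from $A$.
Being power-multiplicative, it is the spectral norm of $B$.
Thus $\Gamma(Z)\subset S$.
With Lemma \ref{sigma}, we get
$$S\subset\Sigma(Y)\subset\Sigma(Z)=\Gamma(Z)\subset S.$$
Finally, every point of $Z$ over $\eta$ lies in $\Sigma(Z)$, by the definition of that set.
\end{proof}

\section{Proof of the main theorem}
We first treat affinoid spaces, where the volume is replaced by the number of points of $\Sigma(Y)$.

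\begin{thm}\label{affinoid}
Let $U$ be an affinoid space, $E\subset U$ a closed complete pluripolar subset, and $Y$ a subvariety of $U\setminus E$ of pure dimension $d$.
Assume that $\Sigma(Y)$ is finite.
Then the closure of $Y$ is a subvariety $Z$ of $U$ of pure dimension $d$, and $\Gamma(Z)=\Sigma(Y)$.
\end{thm}
\begin{proof}
We may assume that $Y$ is nonempty.
By Proposition \ref{max}, we can apply Proposition \ref{structure} with $S=\Sigma(Y)$.
Let $Z$ and $\pi\colon Z\to\D^d$ be as in that proposition.
It remains to show that $Y=Z\setminus E$, and that this set is dense in $Z$.

The subvariety $Y$ is a union of irreducible components of $Z\setminus E$.
Let $Y'$ be the union of the others.
If $Y'$ is nonempty, then Proposition \ref{max} gives a point
$$y\in\Sigma(Y')\subset\Sigma(Z)=\Sigma(Y).$$
This point lies in $Y\cap Y'$ and satisfies $\delta(y)=d$, whereas $\dim(Y\cap Y')<d$.
Hence $Y=Z\setminus E$.

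Suppose that $E\cap Z$ has nonempty interior in $Z$.
The finite map $\pi$ is open, since $Z$ has pure dimension $d$ and $\D^d$ is normal \cite[Lemma 3.2.4]{Ber90}.
So $\pi(E\cap Z)$ contains a closed polydisc of some radius $e^{s_0}<1$ around a $K$-point.
For $s\le0$, let $\xi_s$ be the Gauss point of the polydisc of radius $e^s$ around the same point.
We claim that
\begin{equation}\label{claim}
\xi_s\in\pi(E\cap Z)\qquad\text{for }s_0<s<0.
\end{equation}
Since $\pi(E\cap Z)$ is closed, this implies $\eta=\xi_0\in\pi(E\cap Z)$.
That contradicts $\pi^{-1}(\eta)=\Sigma(Y)\subset Y$, and finishes the proof.

Assume that \eqref{claim} fails for $s=s_1$.
Then $u\ge-b$ on the finite set $\pi^{-1}(\xi_{s_1})$ for some $b\geq0$.
Since $k$ is infinite, for each $j$ there is a linear combination $f_j$ of the $f_{ji}$, with coefficients of absolute value at most $1$, such that $|f_j|=e^{m_ju_j}$ on this finite set.
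We have $|f_j|\le e^{m_ju_j}\le1$ everywhere.

Let $P_j$ be the monic minimal polynomial of $f_j\in\OO(Z)$ over $\Frac T_d$.
Its degree is at most the rank $N$ of $\OO(Z)$.
As $T_d$ is normal and $\OO(Z)$ is torsion-free, we have $P_j\in T_d[t]$, and $T_d[t]/(P_j)\to\OO(Z)$ is finite and injective.
Therefore, at any $\xi\in\D^d$, the absolute values of the roots of $P_j$ are exactly the values of $|f_j|$ on $\pi^{-1}(\xi)$.
The constant term $g_j\in T_d$ of $P_j$ thus satisfies
$$\Bigl(\min_{\pi^{-1}(\xi)}|f_j|\Bigr)^N\le|g_j(\xi)|\le\min_{\pi^{-1}(\xi)}|f_j|.$$
The functions $\varphi_j(s):=m_j^{-1}\log|g_j(\xi_s)|$ are convex, and these inequalities give
$$\lim_{j\to\infty}\varphi_j(s_0)=-\infty,\qquad\varphi_j(s_1)\ge-Nb,\qquad\varphi_j(0)\le0.$$
This is impossible, since $s_0<s_1<0$.
\end{proof}

For the easy direction of Theorem \ref{main}, we quote the following fact from \cite{Duc12} and \cite[Section 2.4]{CLD12}.
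Let $W$ be an affinoid space of pure dimension $d$, and let $g\in(\OO(W)^\times)^d$.
Then the degree of $g$ over $\eta_r$ is finite, and is locally constant in $r$ outside finitely many hyperplanes of $\R^d$.

\begin{lem}\label{easy}
In the situation of Theorem \ref{main}, if $Y$ is contained in a subvariety $Z\subset X$ of pure dimension $d$, then $Y$ has locally finite volume in $X$.
\end{lem}
\begin{proof}
Let $V$, $C$, and $g$ be as in Definition \ref{volume}, and let $Q\subset\R^d$ be a compact box.
The set of points of $Z\cap C$ at which $(\log|g_i|)_i\in Q$ is compact.
Cover it by finitely many affinoid domains of $Z\cap V$ on which the $g_i$ are invertible.
By the fact just quoted, $\deg_{g,C}$ is bounded on $Q$ outside a set of measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the closure of $Y$ is Zariski closed, then it has pure dimension $d$, because $Y$ is open and dense in it.
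Lemma \ref{easy} applies.

Conversely, assume that $Y$ has locally finite volume, and fix $x\in X$.
Let $U$ be an affinoid neighborhood of $x$ in which $E\cap U$ is complete pluripolar.
Since $X$ has no boundary, there is a closed immersion $(z_1,\dots,z_n)$ of $U$ into a closed polydisc of polyradius $(R_i)$ such that $|z_i(x)|<R_i$ for all $i$; see \cite[Section 2.5]{Ber90}.
For real numbers $\rho_i$ with $|z_i(x)|<\rho_i<R_i$, we put
$$C:=\{\,y\in U\mid|z_i(y)|\le\rho_i\text{ for all }i\,\}.$$
This is an affinoid neighborhood of $x$, possibly not strict, and it lies in the interior of $U$.
For $I\subset\{1,\dots,n\}$ of cardinality $d$, put $z_I:=(z_i)_{i\in I}$.
Each $\deg_{z_I,C}$ is finite almost everywhere.
After decreasing the $\rho_i$ slightly, we may therefore assume that
\begin{equation}\label{fibers}
\deg_{z_I,C}\bigl((\log\rho_i)_{i\in I}\bigr)<\infty\qquad\text{for every }I.
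\end{equation}
Put $Y^0:=Y\cap C$.
It suffices to show that the closure of $Y^0$ is Zariski closed in $C$.

Let $L$ be a complete algebraically closed extension of $K$ containing elements $c_i$ with $|c_i|=\rho_i$.
The functions $z_i/c_i$ embed $C_L$ as a Zariski closed subspace of $\D_L^n$.
Let $y\in\Sigma(Y^0_L)$, where $\Sigma$ is taken in $C_L$.
By Lemma \ref{facts} (2), some $d$ of the residue classes of the $(z_i/c_i)(y)$ are algebraically independent over the residue field of $L$.
So, for some $I$, the point $z_I(y)$ is the monomial point over $L$ with radii $(\rho_i)_{i\in I}$.
The fiber of $Y^0_L$ over this point is a base change of the fiber counted in \eqref{fibers}, and hence is finite.
Thus $\Sigma(Y^0_L)$ is finite.
The preimage of $E$ in $C_L$ is complete pluripolar.
By Theorem \ref{affinoid} over $L$, the closure of $Y^0_L$ is the zero set of an ideal $J\subset\OO(C)\widehat\otimes_KL$.

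We now descend to $K$.
Each $h\in J$ lies in $\OO(C)\widehat\otimes_KL_0$ for a closed subspace $L_0\subset L$ of countable type.
Choose a Schauder basis $(e_\nu)$ of $L_0$ as in \cite[Proposition 2.7.2/3]{BGR84}, and write $h=\sum_\nu a_\nu\otimes e_\nu$ with $a_\nu\in\OO(C)$.
Let $W$ be an affinoid domain of $Y^0$, not necessarily strict.
Since $W_L$ is reduced, the image of $h$ in $\OO(W)\widehat\otimes_KL$ is zero.
The map $\OO(W)\widehat\otimes_KL_0\to\OO(W)\widehat\otimes_KL$ is injective \cite{Gru66}.
Hence every $a_\nu$ vanishes on $W$, and so on $Y^0$.

Let $Z\subset C$ be the common zero set of all the $a_\nu$, as $h$ runs over $J$.
It is Zariski closed and contains $Y^0$.
Moreover, $Z_L$ lies in the zero set of $J$, which is the closure of $Y^0_L$.
Projecting to $C$, we find that $Z$ is the closure of $Y^0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alg}]
Every subvariety of $Z^{\an}$ is algebraic by GAGA \cite[Section 3.4]{Ber90}.
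The assertion follows from Theorem \ref{main} and Lemma \ref{easy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
Let $U=\MM(A)\subset X$ be an affinoid domain in which $E\cap U$ is complete pluripolar.
By Theorem \ref{affinoid}, it suffices to show that $\Sigma(Y\cap U)$ is finite.
If it is not, it has an accumulation point $x\in U$.
By Lemma \ref{sigma}, we have $x\notin Y$, and so $x\in E$.

Take power-bounded elements $h_1,\dots,h_s\in A$ whose reductions generate the kernel of $\wt A\to\wt A(x)$.
The neighborhood $\{\max_i|h_i|<1\}$ of $x$ contains a point $y\in\Sigma(Y\cap U)$.
Then $\wt A(y)$ is a quotient of $\wt A(x)$.
So $\delta(x)\ge\dim\wt A(x)\ge d$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rado}]
In both cases, we call the given function $h$.
The extension is unique, so we may work on a connected affinoid neighborhood $U=\MM(A)$ of a point.
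The ring $A$ is a normal domain, say of dimension $d$.
After scaling, we have $|h|\le c<1$.
Let $t$ be the coordinate of $\D^1$.

In case (1), let $Y$ be the graph of $h$ over $U\setminus E$.
It is a subvariety of $(U\setminus E)\times\D^1$.
In case (2), let $Y$ be the graph of $h$ over the subset of $U\cap\Omega$ where $h\ne0$.
By the continuity assumption, it is a subvariety of $U\times(\D^1\setminus\{0\})$.
We may assume that it is nonempty.

Since $|t|<1$ on $Y$, each point of $\Sigma(Y)$ lies over $\Gamma(U)$.
So $\Sigma(Y)$ is finite.
By Theorem \ref{affinoid}, the closure $Z$ of $Y$ in $U\times\D^1$ is a subvariety of pure dimension $d$.
As $|t|\le c$ on $Z$, Lemma \ref{facts} (2) shows that $Z\to U$ is finite.
Every irreducible component of $Z$ therefore maps onto $U$.

A point of $Z$ over $\xi\in\Gamma(U)$ lies in $\Sigma(Z)=\Sigma(Y)\subset Y$.
Near such a point, $Z$ is the graph of $h$.
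Hence $\OO(Z)\otimes_A\HH(\xi)$ has dimension $1$, and $\OO(Z)$ has rank $1$ over $A$.
By normality, $Z\to U$ is an isomorphism.
The function $t$ is the required extension.
In case (2), it vanishes outside the image of $Y$, because $Z\cap\{t\ne0\}=Y$.
\end{proof}

\section{Examples of removed sets and of subvarieties which do not extend}
We close with three examples.
The first two show that neither hypothesis in Theorem \ref{main} can be dropped.
The third is a removed set which is not contained in a hypersurface.

Let $h$ be an entire function of one variable which is not a polynomial.
Let $X=(\PP^1\times\PP^1)^{\an}$, with coordinates $(z,w)$. Let $E=\{z=\infty\}$, and let $Y$ be the graph $w=h(z)$.
For every $r\in\R$, the series $h(z)-w$ has infinitely many zeros over $\HH(\eta_r)$, since its Newton polygon has infinitely many edges.
With $C=\{|w|\le1\}$, we get $\deg_{w,C}(r)=\infty$ for $r\le0$.
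So the volume of $Y$ is not locally finite in $X$, and its closure is not Zariski closed.

Next, let $X=(\PP^1)^{\an}$, and let $E$ consist of the Gauss point alone.
The open unit disc $Y$ is a connected component of $X\setminus E$, and hence a subvariety of it.
Its volume is bounded by that of $X$.
But its closure $Y\cup E$ is not Zariski closed.
Thus Theorem \ref{main} can fail without pluripolarity, even when $E$ is a single point.

Finally, let $X$ be the open unit polydisc with coordinates $z_1,\dots,z_n$, and let $a_1,a_2,\ldots\in K^\times$ be distinct elements of absolute value less than $1$ which tend to $0$.
Let $E$ be the union of the hyperplanes $z_1=0$ and $z_1=a_j$.
The functions
$$u_j:=\log|z_1|+\sum_{i=1}^j2^{-i}\log|z_1-a_i|$$
decrease, and have the form required in Definition \ref{polar}.
At a point where $z_1\neq0$, we have $|z_1-a_i|=|z_1|$ for large $i$.
So the limit of the $u_j$ is $-\infty$ exactly on the closed set $E$.
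No non-zero analytic function near the origin vanishes on $E$, yet Theorem \ref{main} applies to the subvarieties of $X\setminus E$ of every pure dimension.

\end{document}
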